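\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Kbar}{{\bar K}}
\newcommand{\hhat}{\hat h}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lead}{{\mathrm{top}}}

\begin{document}

\title[The Geometric Bogomolov Conjecture for Plane Maps]
{The Geometric Bogomolov Conjecture for Regular Polynomial Maps of the Plane}
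\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:\AA^2\to\AA^2$ be a polynomial map that extends to an endomorphism
of $\PP^2$ of degree $d\ge2$, defined over a function field of
characteristic zero. We determine all curves that contain a Zariski dense
set of points of arbitrarily small canonical height. Such a curve is
preperiodic, or it is a constant curve for an isotrivial map, or it is a
constant fiber of a skew product with isotrivial base. This proves the
geometric dynamical Bogomolov conjecture of Gauthier and Vigny for all
regular polynomial endomorphisms of the plane.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $0$, and let $K$
be the function field of a polarized normal projective variety over $k$ of
positive dimension. A polynomial map
\[
  f=(f_1,f_2):\AA^2_K\longrightarrow\AA^2_K
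\]
of degree $d\ge2$ is \emph{regular} if it extends to an endomorphism of
$\PP^2$. Its canonical height is $\hhat=\lim d^{-n}h\circ f^n$, where $h$ is
the Weil height. We call an irreducible curve $Z\subset\AA^2_\Kbar$
\emph{small} if the set
\[
  \bigl\{z\in Z(\Kbar):\hhat(z)<\epsilon\bigr\}
\]
is infinite for every $\epsilon>0$. We say that $f$ is \emph{isotrivial} if
it has coefficients in $k$ after an affine change of coordinates over
$\Kbar$.

Preperiodic curves are small. There are other examples, because the elements
of $k$ have height zero. The geometric dynamical Bogomolov conjecture of
Gauthier and Vigny~\cite{GV} predicts, for any polarized endomorphism over
$K$, that every subvariety with dense small points is preperiodic or comes
from an isotrivial factor, possibly after passing to a commuting
endomorphism. Our main result proves the conjecture for regular polynomial
maps of the plane, and it lists the curves explicitly.

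\begin{theorem}\label{thm:main}
Let $f:\AA^2_K\to\AA^2_K$ be a regular polynomial map of degree $d\ge2$. An
irreducible curve $Z\subset\AA^2_\Kbar$ is small if and only if one of the
following holds.
\begin{itemize}
\item[(a)] The curve $Z$ is preperiodic.
\item[(b)] In suitable affine coordinates over $\Kbar$, both $f$ and $Z$ are
defined over $k$.
\item[(c)] In suitable affine coordinates $(x,y)$ over $\Kbar$, we have
\[
  x\circ f^2\in k[x]\qquad\text{and}\qquad Z=\{x=c\}\quad\text{with $c\in k$.}
\]
\end{itemize}
\end{theorem}

Taking $k=\bar\QQ$ gives a Manin--Mumford statement for complex maps with
transcendental moduli.

\begin{corollary}\label{cor:MM}
Let $f$ be a regular polynomial map of $\CC^2$ of degree at least $2$ that is
not affinely conjugate to a map with algebraic coefficients. Then every
irreducible curve containing infinitely many preperiodic points is
preperiodic.
\end{corollary}

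\begin{remark}
For abelian varieties the geometric Bogomolov conjecture is a theorem of
Cantat, Gao, Habegger and Xie~\cite{CGHX} in characteristic zero, and of Xie
and Yuan~\cite{XY} in general. Mavraki and Schmidt~\cite{MS} treat split maps
of $(\PP^1)^n$. On $\PP^2$, Gauthier and Vigny~\cite[\S6]{GV} prove their
conjecture for polynomial skew products, and for other maps under a
restriction on the growth of $\deg(f^n|_Z)$.

The closest result for arbitrary regular polynomial maps is due to Dujardin,
Favre and Ruggiero~\cite{DFR}. They prove the Manin--Mumford conjecture, and
the Bogomolov conjecture over number fields, for curves having a point at
infinity that is not eventually superattracting. Effective and uniform
results for such maps are given in~\cite{GT,MY}. The method of~\cite{DFR}
needs a place at which a periodic point at infinity lies in the Julia set.
There is no such place if the point is superattracting, nor, over a function
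field, if the map at infinity is isotrivial. In the latter case the points at
infinity of a small curve need not even be preperiodic.
Theorem~\ref{thm:main} includes these cases. We do not treat endomorphisms of
$\PP^2$ that have no totally invariant line.
\end{remark}

The proof rests on an estimate for equations. A union of small curves of
total degree $D$ has an equation whose size on the filled Julia sets is
subexponential in $D$ (Proposition~\ref{prop:equation}). This is where we use
the H\"older continuity of nonarchimedean Green functions proved by Kawaguchi
and Silverman~\cite{KS}. For a wandering small curve, the estimate forces a
suitably weighted map at infinity to be isotrivial. We then study the
branches of the curve at infinity and find polynomials that are bounded by
$1$ on every filled Julia set. Their level sets produce too many points of
height zero unless $f$ is isotrivial.

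Section~\ref{sec:green} sets up weighted Green functions and states the
results that we quote. Section~\ref{sec:equations} contains the estimate for
equations, and Section~\ref{sec:infinity} applies it to the map at infinity.
The two kinds of branches at infinity are analyzed in
Sections~\ref{sec:fast} and~\ref{sec:slow}. We prove Theorem~\ref{thm:main}
and Corollary~\ref{cor:MM} in Section~\ref{sec:proof}.

\section{Green functions and heights}\label{sec:green}

We normalize the absolute values of $K$ so that $\sum_v\log|c|_v=0$ for
$c\in K^*$. They are discrete and trivial on $k$, and an element with
$|c|_v\le1$ for all $v$ lies in $k$. We replace $K$ by a finite extension
whenever convenient. Sums over places at an algebraic point are averaged over
its conjugates. Analytic spaces are Berkovich spaces over the completed
algebraic closure $\CC_v$ of $K_v$, and vectors carry the maximum norm.

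We use potential theory on curves as developed in~\cite{Th}. Thus the mass of
$dd^cu$ at a point is the sum of the outgoing slopes of $u$, the logarithm of
the absolute value of an analytic function has integer slopes, and a
subharmonic function that attains its maximum on a connected open set is
constant.

\begin{definition}
Let $\alpha,\beta$ be coprime positive integers. We put
\[
  X=x^\beta,\quad Y=y^\alpha,\quad \Pi=(X,Y),\quad \xi=X/Y,\quad
  \eta=1/\alpha\beta,
\]
and we grade polynomials by $\wt x=1/\beta$ and $\wt y=1/\alpha$. The part of
$P$ of highest weight is denoted $P^\lead$. The weights $(\alpha,\beta)$ are
\emph{admissible} if $\wt f_1=d/\beta$ and $\wt f_2=d/\alpha$, and the origin
is the only common zero of $f_1^\lead$ and $f_2^\lead$.
\end{definition}

The weights $(1,1)$ are always admissible. For admissible weights we have
\begin{equation}\label{eqn:HE}
  \Pi\circ f=H\circ\Pi+E\qquad\text{with}\qquad \wt E\le d-\eta,
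\end{equation}
where $H$ is a pair of coprime forms of degree $d$. We call the rational map
$\phi(\xi)$ defined by $H$ the \emph{map at infinity}. The Green functions
\[
  G_v=\lim_{n\to\infty}\frac1{d^n}\log^+\|\Pi\circ f^n\|_v,
  \qquad
  G_v^H=\lim_{n\to\infty}\frac1{d^n}\log\|H^n\|_v
\]
are uniform limits. For each $n$ we have $\|\Pi\circ f^n\|=\|H^n\circ\Pi\|$
outside a bounded set, so
\begin{equation}\label{eqn:robin}
  G_v(z)-G_v^H\bigl(\Pi(z)\bigr)\longrightarrow0
  \qquad\text{as $\|z\|\to\infty$.}
\end{equation}
The Green functions for two systems of weights are bounded by multiples of
one another, uniformly in $v$. In particular, the \emph{filled Julia set}
$\Kcal_v=\{G_v=0\}$ does not depend on the weights. It is compact, and we
write
\[
  \|P\|_v=\max_{\Kcal_v}|P|.
\]
At all but finitely many places, $f$ has good reduction on $\PP^2$. We call
these places \emph{good}. There $\Kcal_v$ is the unit polydisk and $\|P\|_v$
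is the Gauss norm.

We next state the results from the literature on which we rely.

\begin{theorem}\label{thm:known}
\textup{(a)} Let $\Dcal$ be a divisor of positive degree on a smooth
projective curve over $K$. Let $(G_v)$ be the Green functions of a
semipositive adelic metric on $\mathcal O(\Dcal)$, with height $h_\Dcal$ and
self-intersection $\bar\Dcal^2$. For every integer $m\ge1$ and every nonzero
rational function $Q$,
\[
  m\bar\Dcal^2=h_\Dcal(m\Dcal+\operatorname{div}Q)
     +\sum_v\int\bigl(mG_v-\log|Q|_v\bigr)\,dd^cG_v.
\]
If some sequence of distinct points has height tending to $0$, then
$\bar\Dcal^2\le0$. If moreover $\bar\Dcal^2=0$, the Galois orbits of these
points equidistribute to $dd^cG_v/\deg\Dcal$.

\noindent\textup{(b)} The canonical probability measure $\mu_v$ of $f$ is
supported on $\Kcal_v$ and satisfies $f_*\mu_v=\mu_v$ and
$f^*\mu_v=d^2\mu_v$. The Galois orbits of a generic net of points with
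$\hhat\to0$ equidistribute to $\mu_v$. There is a constant $C$ such that
every nonzero $P\in\CC_v[x,y]$ satisfies
\begin{equation}\label{eqn:mahler}
  \int\log|P|\,d\mu_v\ge\log\|P\|_{\mathrm{Gauss}}-C\deg P.
\end{equation}

\noindent\textup{(c)} For a nonisotrivial rational map of $\PP^1$ of degree
at least $2$, every point of canonical height zero is preperiodic, and there
is a place at which the canonical measure has no atoms.

\noindent\textup{(d)} For a nonisotrivial endomorphism of $\PP^2$ of degree
at least $2$, every point of canonical height zero is preperiodic or lies on
a preperiodic curve.
\end{theorem}

\begin{proof}
The induction formula in (a) is~\cite[Th\'eor\`eme~4.1]{CLT}. The inequality
in (a) and both equidistribution statements are
in~\cite[Theorem~1.1 and \S5]{Gu}. For the invariance of $\mu_v$
see~\cite[\S2.8]{CL}. Since $\mu_v$ does not charge the line at
infinity~\cite{CLT}, invariance shows that it is supported on $\Kcal_v$.
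Passing from the standard metric to the canonical one changes the local
heights in the induction formula for $P$ on $\PP^2$ by $O(\deg P)$, which
gives~\eqref{eqn:mahler}.

For (c) see~\cite{Ba2}, together with the fact that an atom forces potential
good reduction~\cite[Th\'eor\`eme~E]{FRL}. Part (d) is the geometric
Northcott property of~\cite{GV}, applied over the field of definition of the
point.
\end{proof}

Let $Z$ be a geometrically irreducible curve defined over $K$. We write
$Z_n=f^n(Z)$, we let $D_n$ be its degree, and we let $s_n\in K[x,y]$ be a
reduced equation for it. The map $Z\to Z_n$ has degree $d^nD_0/D_n$.

Let $\tilde Z$ be the smooth projective model of $Z$. For a point
$p\in\tilde Z$ at infinity, let $M_p$ be the order of the pole of $\Pi$ at
$p$, and put $a_p=\xi(p)\in\PP^1$. By~\eqref{eqn:HE}, the pair
$\Pi\circ f^n$ has a pole of order $d^nM_p$ at $p$, and
$\xi\circ f^n(p)=\phi^n(a_p)$. Hence the $G_v$ define a semipositive adelic
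metric for the divisor $\Dcal=\sum M_p[p]$. We put
$\mu_{Z,v}=dd^cG_v/\deg\Dcal$.

Part (a) of the next lemma is the weighted form of an observation
in~\cite[\S1]{DFR}.

\begin{lemma}\label{lem:small}
Let $Z$ be a small curve, and fix admissible weights.
\begin{itemize}
\item[(a)] Each $G_v$ is harmonic on the part of $\tilde Z$ where
$0<G_v<\infty$, and each $a_p$ has canonical height zero for $\phi$.
\item[(b)] Let $Q\in K[x,y]$ be nonconstant on $Z$, with $\|Q\|_v\le1$ for all
$v$. Then every zero of $Q$ on $Z$ has canonical height zero.
\item[(c)] If $Z$ is not preperiodic, then the measures
$\mu_{Z_n,v}=f^n_*\mu_{Z,v}$ converge weakly to $\mu_v$.
\end{itemize}
\end{lemma}

\begin{proof}
At affine points $h_\Dcal=\sum_vG_v$ is comparable to $\hhat$, and
\eqref{eqn:robin} gives $h_\Dcal(p)=\hhat_\phi(a_p)$. By
Theorem~\ref{thm:known}(a),
\[
  0\ge\bar\Dcal^2=\sum_pM_p\hhat_\phi(a_p)+\sum_v\int G_v\,dd^cG_v.
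\]
All the terms are nonnegative, so they all vanish. This proves (a). The
induction formula for $Q$ now says that the sum of the heights of the affine
zeros of $Q$ is $\sum_v\int\log|Q|_v\,dd^cG_v\le0$, which proves (b).

The small points of $Z$ equidistribute to $\mu_{Z,v}$, so
$f^n_*\mu_{Z,v}=\mu_{Z_n,v}$. If the convergence in (c) failed for some test
function, the small points on infinitely many of the distinct curves $Z_n$
would furnish a generic net contradicting Theorem~\ref{thm:known}(b).
\end{proof}

\begin{lemma}\label{lem:criterion}
If a curve that is not preperiodic contains uncountably many points of
canonical height zero, then $f$ is isotrivial.
\end{lemma}

\begin{proof}
Let $s$ be the equation of a curve of degree $D$ in $\PP^2$ that is fixed by
$f^n$. Its norm under $f^n$ is proportional to $s^{d^n}$. On the projective
space of forms of degree $D$, the norm and the $d^n$-th power are morphisms
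of degrees $d^{2n}$ and $d^n$, so they cannot agree along a curve. Hence
there are finitely many periodic curves of each degree and period.

It follows that only countably many points of the given curve are preperiodic
or lie on a preperiodic curve. By Theorem~\ref{thm:known}(d), the map $f$ is
projectively conjugate to a map over $k$. The line at infinity becomes one of
the finitely many invariant lines of that map, so it is defined over $k$, and
we may take the conjugacy to be affine.
\end{proof}

\section{The equations of small curves}\label{sec:equations}

In this section we bound the equation of a union of small curves. We start
with an inequality of Bernstein--Walsh type.

\begin{lemma}\label{lem:BW}
Fix a place $v$ and admissible weights. Let $\Sigma$ be a compact subset of
the Berkovich plane, and suppose that there is a $C\ge1$ such that
\[
  |P(z)|\le\bigl(C\max\{1,\|\Pi(z)\|\}\bigr)^{\wt P}\max_\Sigma|P|
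\]
for all $P\in\CC_v[x,y]$ and all $z$. Then
\[
  |P(z)|\le\exp\bigl(\wt(P)G_v(z)\bigr)
      \liminf_{n\to\infty}\max_{f^{-n}(\Sigma)}|P|.
\]
\end{lemma}

\begin{proof}
The map $f^n$ is finite and flat, so the $i$-th elementary symmetric function
of the values of $P$ on its fibers is a polynomial $\sigma_i$. Comparing
growth at infinity gives $\wt\sigma_i\le i\wt(P)/d^n$. Also
$\max_\Sigma|\sigma_i|\le\max_{f^{-n}(\Sigma)}|P|^i$. Hence
\[
  |P(z)|\le\max_i\bigl|\sigma_i(f^n(z))\bigr|^{1/i}
  \le\bigl(C\max\{1,\|\Pi(f^n(z))\|\}\bigr)^{\wt(P)/d^n}
     \max_{f^{-n}(\Sigma)}|P|.
\]
Now let $n\to\infty$.
\end{proof}

We apply the lemma to a set $\Sigma=\{G_v\le R\}$ containing the unit
polydisk. Its preimages decrease to $\Kcal_v$, which gives the first of the
inequalities
\begin{equation}\label{eqn:BW}
  \begin{aligned}
  \log|P|&\le\log\|P\|_v+\wt(P)\,G_v,\\
  \log|P^\lead|&\le\log\|P\|_v+\wt(P)\,G_v^H\circ\Pi.
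  \end{aligned}
\end{equation}
For the second, evaluate the first at $(\lambda^\alpha x,\lambda^\beta y)$,
let $|\lambda|\to\infty$, and use~\eqref{eqn:robin}.

\begin{proposition}\label{prop:equation}
There is a constant $C=C(f,K)$ with the following property. If $S\in K[x,y]$
is squarefree of degree $D\ge1$ and every component of $\{S=0\}$ is small,
then
\[
  \sum_v\log\|S\|_v\le CD^{2/3}\log(2D).
\]
\end{proposition}

\begin{proof}
We use the weights $(1,1)$. Let $V_m$ be the space of polynomials of degree
at most $m$, and put
\[
  l=\lceil D^{2/3}\rceil,\qquad m=D+l,\qquad r=\dim V_m,\qquad r'=\dim V_l.
\]

We first construct a basis of $V_m$ of the kind used by Baker~\cite{Ba1} and
Looper~\cite{Lo}. Since $f_1^\lead$ and $f_2^\lead$ are coprime, induction on
the degree shows that every $P\in V_m$ is a sum $\sum_bb\cdot(P_b\circ f)$.
Here $b$ runs over the monomials of degree at most $2d-2$, and
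$\deg b+d\deg P_b\le m$. Iterating, we see that $V_m$ is spanned by products
$\prod_jb_j\circ f^j$ with at most $1+\log_dm$ factors. We have
$\|b\circ f^j\|_v\le\|b\|_v$, so some basis $P_1,\dots,P_r$ satisfies
\begin{equation}\label{eqn:basis}
  \sum_v\log\|P_j\|_v\le C\log(2D)\qquad\text{for all $j$.}
\end{equation}

A polynomial that vanishes at all sufficiently small points of $\{S=0\}$ is
divisible by $S$. We may therefore choose points $z_1,\dots,z_{r-r'}$ on this
curve such that $m\sum\hhat(z_i)\le1$ and such that $SV_l$ is the common
kernel of the evaluations at the $z_i$. Let $\pi:V_m\to V_l$ be linear with
$\pi(SQ)=Q$. Let $\Theta\in\Kbar^*$ be the determinant of the isomorphism
\[
  P\longmapsto\bigl(P(z_1),\dots,P(z_{r-r'}),\pi(P)\bigr)
\]
with respect to the $P_j$ and the monomial basis of $V_l$. Row operations
show that $\Theta$ does not depend on $\pi$, so we may choose $\pi$
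separately at each place.

At a good place let $B$ be the unit polydisk, and put $\rho=1$. At a bad
place, choose $z_0\in\CC_v^2$ with
\[
  \log|S(z_0)|\ge\log\|S\|_v-1\qquad\text{and}\qquad G_v(z_0)\le1/D.
\]
The function $G_v$ is H\"older continuous on bounded subsets of $\CC_v^2$
by~\cite[Theorem~1(a)]{KS}. Hence $G_v\le2/D$ on a polydisk $B$ about $z_0$
whose radius $\rho\in|\CC_v^*|$ satisfies $0\le\log(1/\rho)\le C\log(2D)$.

The supremum norm $|\cdot|_B$ is multiplicative, and the monomials in
rescaled coordinates on $B$ are orthonormal for it. Projecting along an
orthogonal complement of $SV_l$ gives a map $\pi$ with
$|\pi(P)|_B\le|P|_B/|S|_B$. Changing from the rescaled monomials of $V_l$ to
the usual ones costs at most a factor $\rho^{-lr'}$ in the determinant. So
\eqref{eqn:BW} yields
\begin{multline*}
  \log|\Theta|_v\le\sum_j\log\|P_j\|_v+m\sum_iG_v(z_i)\\
  +r'\Bigl(m\sup_BG_v+l\log(1/\rho)-\log|S|_B\Bigr).
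\end{multline*}
We sum over $v$ and use the product formula and~\eqref{eqn:basis}. This gives
\[
  \sum_v\log\|S\|_v\le C\Bigl(\frac r{r'}+l\Bigr)\log(2D),
\]
and both $r/r'$ and $l$ are $O(D^{2/3})$.
\end{proof}

When the canonical measures have atoms, the error term disappears.

\begin{proposition}\label{prop:atoms}
Suppose that $\mu_v$ has an atom for every $v$. Then the equation $s$ of any
small curve satisfies $\sum_v\log\|s\|_v\le0$.
\end{proposition}

\begin{proof}
Let $\zeta$ be an atom of $\mu_v$ of maximal mass $c$. Every preimage of an
atom is an atom, because $f^*\mu_v=d^2\mu_v$. The equality $f_*\mu_v=\mu_v$
then shows that $f(\zeta)$ has mass $c$ and that $\zeta$ is its only
preimage. Thus $f$ permutes the finitely many atoms of mass $c$, and
$f^{-j}(\zeta)=\{\zeta\}$ for some $j\ge1$. At good places $\zeta$ is the
Gauss point and we can take $j=1$, so one value of $j$ works for all $v$.

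We have
\[
  \int\log|P|\,d\mu_v\le c\log|P(\zeta)|
     +(1-c)\bigl(\log\|P\|_{\mathrm{Gauss}}+C\deg P\bigr).
\]
Together with~\eqref{eqn:mahler}, this shows that $\Sigma=\{\zeta\}$
satisfies the hypothesis of Lemma~\ref{lem:BW} for the weights $(1,1)$. Hence
$\|P\|_v=|P(\zeta)|$ for every $P$.

Let $n$ be a multiple of $j$. The norm of $s=s_0$ under $f^n$ has absolute
value $|s(\zeta)|^{d^{2n}}$ at $\zeta$, and it is a constant multiple of
$s_n^{d^nD_0/D_n}$. By the product formula and
Proposition~\ref{prop:equation},
\[
  d^{2n}\sum_v\log\|s\|_v=\frac{d^nD_0}{D_n}\sum_v\log\|s_n\|_v\le Cd^n.
\]
The result follows on letting $n\to\infty$.
\end{proof}

\section{The map at infinity}\label{sec:infinity}

A point of $\PP^1$ is \emph{exceptional} for $\phi$ if its backward orbit is
finite. Such a point is totally invariant under $\phi^2$. Our reason for
allowing weights is to move a branch of the curve away from the exceptional
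points.

\begin{proposition}\label{prop:weights}
Let $Z$ be an irreducible curve. After replacing $f$ by $f^2$ and making a
linear change of coordinates, one of the following holds.
\begin{itemize}
\item[(a)] For some admissible weights, some $a_p$ is not exceptional.
Further, if $\phi$ is isotrivial, then $H$ has coefficients in $k$.
\item[(b)] We have $f_1\in K[x]$, and $Z$ is a line $x=c$.
\item[(c)] We have $f=(f_1(x),f_2(y))$, and on $\tilde Z$ the functions $x$
and $y$ are nonconstant and have no common pole.
\end{itemize}
\end{proposition}

\begin{proof}
We postpone the last assertion of (a). Fix a point $p$ at infinity. We may
assume that $a_p$ is totally invariant for the weights $(1,1)$, and we choose
coordinates with $a_p=0$. Then $f_1$ is a multiple of $x^d$ plus terms of
lower degree, and $y^d$ occurs in $f_2$. Let $t_0$ be the maximum of $0$ and
the numbers $j/(d-i)$, where $x^iy^j$ occurs in $f_1$ and $i<d$. Put
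\[
  t=\max\{t_0,\ \ord_px/\ord_py\}<1.
\]

Suppose that $t>0$, and write $t=\alpha/\beta$ in lowest terms. These weights
are admissible, since $f_1^\lead$ contains $x^d$ and $f_2^\lead$ is a
multiple of $y^d$. The map $\phi$ is a polynomial, and $a_p\ne\infty$. If
$t>t_0$, then $\phi$ is a monomial and $a_p\ne0$, so $a_p$ is not
exceptional. If $t=t_0$, then
\[
  \phi(\xi)=\xi^r\phi_1(\xi)^\beta,
\]
where $\beta\ge2$ and $\phi_1$ has a nonzero root. So $0$ is a critical value
that is not totally invariant. A finite exceptional point of a polynomial is
totally invariant and is its only finite critical value. Hence there is none,
and again $a_p$ is not exceptional.

Suppose that $t=0$. Then $f_1\in K[x]$ and $x$ is finite at $p$. If $x$ is
constant on $Z$, we have (b). Otherwise we repeat the argument at a pole $p'$
of $x$. Either we reach (a), or we find a linear form, which we rename $y$,
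that is finite at $p'$ and satisfies $y\circ f\in K[y]$. Now all weights are
admissible and $\phi$ is a monomial. If $x$ and $y$ have a common pole, we
choose the weights so that $\xi\ne0,\infty$ there, and we have (a). Otherwise
we have (c).

Finally, suppose that $\phi$ is isotrivial in (a). For the weights $(1,1)$ a
linear change puts its coefficients in $k$, and for a monomial it suffices to
rescale $x$. In the remaining case $0$ and $\infty$ are critical values. They
are constants in any model of $\phi$ over $k$, so again it suffices to
rescale $x$. Then $H$ is a scalar multiple of a pair of forms over $k$. A
substitution $(\lambda^\alpha x,\lambda^\beta y)$ removes the scalar.
\end{proof}

Let $s$ be an equation of $Z$. The product of the polynomials
$s(\lambda^\alpha x,\lambda^\beta y)$ over $\lambda^{\alpha\beta}=1$ is an
equation of the cycle $\Pi_*Z$ in the $(X,Y)$-plane. Intersecting with the
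line at infinity, we find that
\begin{equation}\label{eqn:top}
  \text{$(s^\lead)^{\alpha\beta}$ is a form in $(X,Y)$ with divisor }
  \Delta(Z)=\sum_pM_p[a_p].
\end{equation}
Note that $\Delta(Z_n)$ is proportional to $\phi^n_*\Delta(Z)$.

\begin{proposition}\label{prop:isoinfinity}
Assume that $k$ is uncountable. Let $Z$ be small and not preperiodic, and fix
admissible weights for which some $a_p$ is not exceptional. Then $\phi$ is
isotrivial.
\end{proposition}

\begin{proof}
Suppose not. By Lemma~\ref{lem:small}(a) and Theorem~\ref{thm:known}(c), the
points $a_p$ are preperiodic. Replacing $Z$ by an image and $f$ by an
iterate, we may assume that they are fixed. Let $A$ be a form with divisor
$\Delta=\Delta(Z)$, and consider the functions
\[
  u_v=\log|A|_v-(\deg A)G^H_v\qquad\text{on $\PP^1(\CC_v)$.}
\]

Let $S=s_0s_1\cdots s_n$. By~\eqref{eqn:top}, a power of $S^\lead$ is a
constant multiple of a power of $A\circ\Pi$. Hence~\eqref{eqn:BW} and the
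product formula give
\[
  \sum_v\sup u_v\le\frac{\deg A}{\wt S}\sum_v\log\|S\|_v.
\]
Letting $n\to\infty$ and using Proposition~\ref{prop:equation}, we get
$\sum_v\sup u_v\le0$. On the other hand, if $b$ is preperiodic for $\phi$ and
$A(b)\ne0$, then $\sum_vu_v(b)=-(\deg A)\hhat_\phi(b)=0$. Therefore
\[
  u_v(b)=\sup u_v\qquad\text{for all such $b$ and all $v$.}
\]

The rational function $\psi=(A\circ H)/A^d$ is not constant, since otherwise
the support of $\Delta$ would be totally invariant. It satisfies
$\log|\psi|_v=u_v\circ\phi-du_v$. So for all preperiodic $b$ outside a finite
set, the numbers $|\psi(b)|_v$ do not depend on $b$. After multiplying $\psi$
by a scalar, we have $\psi(b)\in k$ for all of these points.

The image of $(\psi,\psi\circ\phi)$ in $\PP^1\times\PP^1$ thus has infinitely
many $k$-points, so it is defined over $k$. It follows that $\phi$ maps the
set $\psi^{-1}(\PP^1(k))$ into itself. This set has bounded height, so all of
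its points have canonical height zero. It is uncountable, contradicting
Theorem~\ref{thm:known}(c).
\end{proof}

\section{Fast branches}\label{sec:fast}

In this section and the next, $Z$ is small and not preperiodic, $H$ has
coefficients in $k$, and some $a_p$ is not exceptional. We write $a_n$ for
the image of this point under $\phi^n$.

By Lemma~\ref{lem:small}(a), the divisors $\Delta(Z_n)$ are supported in
$\PP^1(k)$. Using~\eqref{eqn:top}, we normalize the equations so that
$s_n^\lead\in k[x,y]$. Evaluating~\eqref{eqn:BW} at a point of $k^2$ then
shows that
\begin{equation}\label{eqn:atleastone}
  \|S\|_v\ge1\qquad\text{for all $v$ and every product $S$ of the $s_n$.}
\end{equation}

We are free to replace $f$ by an iterate, to replace $Z$ by an image, and to
interchange $x$ and $y$. So we may assume that $a_n\ne\infty$ for all $n$ and
that one of the following holds.
\begin{itemize}
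\item[(I)] The points $a_n$ are distinct and not critical. We put $e=1$.
\item[(II)] The point $a_0$ is fixed, with local degree $e<d$.
\end{itemize}
Let $\Pcal$ be the set of points $p\in\tilde Z$ at infinity such that
$\phi^n(\xi(p))=a_n$ for large $n$. Passing to a further image, we may assume
that $\xi(p)=a_0$ for all $p\in\Pcal$.

\begin{definition}
On $\tilde Z$ we put $Y_n=Y\circ f^n$ and $w_n=\xi\circ f^n-a_n$. A point
$p\in\Pcal$ is \emph{fast} if $\inf_nd^{-n}\ord_pw_n>0$. Otherwise it is
\emph{slow}.
\end{definition}

\begin{proposition}\label{prop:fast}
If some $p\in\Pcal$ is fast, then we are in case \textup{(I)} and the degrees
$D_n$ are bounded.
\end{proposition}

\begin{proof}
Give $\LL=\Kbar((1/y))$ the absolute value that is trivial on $\Kbar$ and has
$\log|y|=1/\alpha$. Let $B$ be the disk $\log|x|\le1/\beta$ in an algebraic
closure of $\LL$. A polynomial $P(x,y)$ has supremum norm $\exp(\wt P)$ on
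$B$.

The image of the branch $p$ in $Z_n$ determines a root $\rho_n\in B$ of
$s_n(\,\cdot\,,y)$. Let $A_n\in\LL[x]$ be its minimal polynomial. Its degree
is the order of the pole of $y$ on that branch of $Z_n$. Since $y\circ f^n$
has a pole of order $d^nM_p/\alpha$ at $p$ and $Z\to Z_n$ has degree
$d^nD_0/D_n$, we have
\begin{equation}\label{eqn:degA}
  \deg A_n\ge cD_n.
\end{equation}
Here and below $c$ denotes a positive constant independent of the indices.

For monic irreducible $A,A'\in\LL[x]$ with roots in $B$, let $I(A,A')$ be the
average of $1/\beta-\log|\rho-\rho'|$ over their pairs of roots. We need the
ultrametric inequality for plane branches (cf.~\cite{Pl}),
\begin{equation}\label{eqn:ultra}
  I(A',A'')\ge\min\bigl\{I(A,A'),I(A,A'')\bigr\}.
\end{equation}
To see it, let $\nu_A(t)$ be the number of closed disks of radius
$\exp(1/\beta-t)$ that contain a root of $A$. These disks form one Galois
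orbit. The orbits for $A$ and $A'$ coincide up to some value $t(A,A')$ and
are disjoint afterwards. Thus $I(A,A')=\int_0^{t(A,A')}dt/\nu_A(t)$, which
implies~\eqref{eqn:ultra}.

Factoring a polynomial $P$ over $\LL$ and evaluating at $\rho_n$ gives
\begin{equation}\label{eqn:contact}
  \wt P+\frac{\ord_p(P\circ f^n)}{d^nM_p}=\sum_A(\deg A)\,I(A_n,A).
\end{equation}
The sum is over the irreducible factors of $P$ with roots in $B$, counted
with multiplicity.

First take $P=s_m$ with $m\ne n$. The function $s_m\circ f^n$ is nonzero on
$\tilde Z$ and has $O(d^nD_m)$ poles, so the left side
of~\eqref{eqn:contact} is $O(D_m)$. By~\eqref{eqn:degA}, there is a constant
$C_1$ such that
\begin{equation}\label{eqn:bezout}
  I(A_n,A_m)\le C_1\qquad\text{for all $m\ne n$.}
\end{equation}

Next take $P=(X-a_{n+j}Y)\circ f^j$. The left side of~\eqref{eqn:contact} is
now $\ord_p(w_{n+j})/d^nM_p\ge cd^j$. A factor $A$ contributes only if its
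roots satisfy $|\xi-a_n|<1$. The leading form of $P$, as a form in $(X,Y)$,
vanishes to order $e^j$ at $a_n$, so $P$ has $\beta e^j$ such roots. Hence
$P$ has a factor $A$ with
\[
  \deg A\le\beta e^j\qquad\text{and}\qquad I(A_n,A)\ge c(d/e)^j.
\]

In case (II) the polynomial $P$ does not depend on $n$. Choose $j$ with
$c(d/e)^j>C_1$. Two values of $n$ give the same factor $A$, and then
\eqref{eqn:ultra} contradicts~\eqref{eqn:bezout}. So we are in case (I).
Letting $j\to\infty$, we see that $\rho_n$ is a limit of elements of degree
at most $\beta$ over $\LL$. Krasner's lemma gives $\deg A_n\le\beta$, and
\eqref{eqn:degA} bounds $D_n$.
\end{proof}

\begin{proposition}\label{prop:bounded}
If the degrees $D_n$ are bounded, then there are infinitely many $n$ such
that $\|s_n\|_v=1$ for all $v$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:equation}, a product $S$ of $N$ distinct polynomials
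$s_n$ satisfies
\begin{equation}\label{eqn:littleo}
  \sum_v\log\|S\|_v=o(N),
\end{equation}
and each term is nonnegative by~\eqref{eqn:atleastone}. At good places the
norm is multiplicative, and the nonzero values of $\log\|s_n\|_v$ are bounded
below by a positive constant. So for infinitely many $n$ we have
$\|s_n\|_v=1$ at every good place. At bad places $\|s_n\|_v$ is bounded, by
Proposition~\ref{prop:equation} and~\eqref{eqn:atleastone}. The coefficients
of these $s_n$ therefore have bounded polar divisors, so these $s_n$ span a
finite dimensional vector space over $k$.

Among them choose an infinite subset whose span $W$ has the least possible
dimension. Suppose that one of its members has absolute value $\lambda>1$ at
a point $\zeta\in\Kcal_v$. The set $\{P\in W:|P(\zeta)|<\lambda\}$ is a
proper $k$-subspace, so it contains only finitely many members. A product of
$N$ others has $\log\|S\|_v\ge N\log\lambda$, contradicting
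\eqref{eqn:littleo}.
\end{proof}

\section{Slow branches}\label{sec:slow}

We keep the notation of Section~\ref{sec:fast}, and we show that slow
branches produce atoms. For a point $p\in\tilde Z$ at infinity, let
$\Omega_v$ be the connected component of $\{G_v>0\}$ that contains $p$. Its
boundary is nonempty, and $G_v$ vanishes there.

We will use the following fact twice. If positive measures on a compact
Hausdorff space converge weakly and each has an atom of mass at least $c$,
then so does the limit, at any cluster point of those atoms.

\begin{lemma}\label{lem:slopes}
Let $Z$ be any small curve. If the nonzero slopes of $G_v$ on $\Omega_v$ have
absolute value at least $c>0$, then $\mu_{Z,v}$ has an atom.
\end{lemma}

\begin{proof}
Let $r>0$. Follow a path from $p$ to the boundary of $\Omega_v$ until $G_v$
first takes the value $r$. A harmonic function is piecewise affine along a
path, so $dd^c\max\{G_v,r\}$ has mass at least $c$ at that point. As $r\to0$,
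these measures converge to $dd^cG_v$.
\end{proof}

\begin{lemma}\label{lem:schwarz}
Let $t>0$ and $c\in K^*$. Suppose that for each $v$ there is a subharmonic
function $\psi_v$ on $\Omega_v$ with $\psi_v\le tG_v$ and
$\psi_v(p)=\log|c|_v$. Then every $\psi_v$ is identically zero.
\end{lemma}

\begin{proof}
The maximum principle gives $\psi_v\le0$. The product formula then gives
$\psi_v(p)=0$, so $\psi_v$ attains its maximum.
\end{proof}

\begin{proposition}\label{prop:slow}
If every $p\in\Pcal$ is slow, then $D_n\to\infty$ and $\mu_v$ has an atom for
every $v$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:small}(c), for the second assertion it is enough to find an
atom of $\mu_{Z_n,v}$ for one value of $n$. We proceed in five steps.

\smallskip\noindent\emph{Step 1. Orders of contact.}
By~\eqref{eqn:HE}, the functions $w_{n+1}$ and $\phi(a_n+w_n)-a_{n+1}$ agree
at $p$ to order at least $\eta d^nM_p$. So if
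$\ord_pw_n\le\eta d^nM_p/4d$, then $\ord_pw_{n+1}=e\ord_pw_n$, and the
inequality persists. Replacing $Z$ by an image, we may assume that
\[
  \ord_pw_n=e^no_p\quad\text{and}\quad o_p/M_p\le\eta/4d
  \qquad\text{for all $p\in\Pcal$ and $n\ge0$,}
\]
where $o_p=\ord_pw_0$. The local degree $\delta_n$ of $\tilde Z\to\tilde Z_n$
at $p$ divides both $e^no_p$ and $d^nM_p$. Hence the order $d^nM_p/\delta_n$
of the pole of $Y$ on the image branch tends to infinity, and so does $D_n$.

\smallskip\noindent\emph{Step 2. Two formulas for the Green function.}
Let $t$ be the minimum of $o_p/M_p$ on $\Pcal$, and let $\Pcal_0$ be the set
where it is attained. Fix $p\in\Pcal_0$, and write $o=o_p$ and $M=M_p$.
Choose a local parameter $\tau\in K(Z)$ at $p$ with
$Y=\tau^{-M}(1+O(\tau))$.

Fix $v$, and drop it from the notation. Since $H$ is defined over $k$, there
is an $R>0$ such that the sets $\{G>R\}$ and $\{\log\|\Pi\|>R\}$ coincide,
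and on this set
\[
  G=\log\|\Pi\|\qquad\text{and}\qquad\log\|E\|\le(d-\eta/2)G.
\]
In particular, $G=-M\log|\tau|$ near $p$. Let $\Omega_n$ be the component of
$\{d^nG>R\}$ that contains $p$. These sets increase to $\Omega$.

On $\Omega_n$ the function $\log|Y_n|-d^nG$ is subharmonic, nonpositive, and
zero at $p$, so it vanishes identically. Thus $w_n$ is analytic and bounded
by $1$ on $\Omega_n$. Since $w_n(p)=0$, we have $|w_n|<1$ there. At points at
infinity $w_n$ takes values in $k$, so all points at infinity of $\Omega$
belong to $\Pcal$.

On $\Omega_n$ we have $|\phi(a_n+w_n)-a_{n+1}|=|w_n|^e$, and~\eqref{eqn:HE}
gives
\begin{equation}\label{eqn:error}
  \log\bigl|w_{n+1}-\bigl(\phi(a_n+w_n)-a_{n+1}\bigr)\bigr|
  \le-\tfrac12\eta d^nG\le-2te^{n+1}G.
\end{equation}
It follows that the expressions
\[
  \psi=\max\bigl\{e^{-n}\log|w_n|,\,-2tG\bigr\}+tG
\]
for $n$ and $n+1$ agree on $\Omega_n$. They define a function $\psi\le tG$ on
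$\Omega$. It is subharmonic, at the points at infinity because $t$ is
minimal, and $\psi(p)=\log|c|$, where $w_0=c\tau^o+\cdots$.
Lemma~\ref{lem:schwarz} gives $\psi=0$. We have proved that
\begin{equation}\label{eqn:two}
  \log|Y_n|=d^nG\qquad\text{and}\qquad\log|w_n|=-te^nG
  \qquad\text{on $\Omega_n$.}
\end{equation}
In particular, all points at infinity of $\Omega$ belong to $\Pcal_0$.

Let $g=\gcd(d,e)$. By~\eqref{eqn:two}, a slope $\lambda$ of $G$ on $\Omega_n$
satisfies $d^n\lambda\in\ZZ$ and $oe^n\lambda\in\ZZ$. If $g=1$, then
$o\lambda\in\ZZ$, and Lemma~\ref{lem:slopes} finishes the proof. From now on
we assume that $g\ge2$, so that we are in case~(II).

\smallskip\noindent\emph{Step 3. A bounded analytic function.}
There are constants $\kappa,\kappa'\in k^*$ such that
\[
  w_{n+1}=\kappa w_n^e(1+\epsilon_n)\qquad\text{and}\qquad
  Y_{n+1}=\kappa'Y_n^d(1+\epsilon_n'),
\]
where $\log|\epsilon_n|$ and $\log|\epsilon'_n|$ are at most $-te^nG$ on
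$\Omega_n$. This follows from~\eqref{eqn:HE}, \eqref{eqn:error}
and~\eqref{eqn:two}.

Choose $N=N(n)\ge1$ so that $u_n=w_n^{N/e^n}Y_n^{Nt/d^n}$ has integer
exponents. At every place $|u_n|=1$ on $\Omega_n$. Hence $u_n(p)\in k^*$, and
$|u_n/u_n(p)-1|<1$ on $\Omega_n$. The residue characteristic is zero, so
\[
  \Phi_n=\frac1N\log\frac{u_n}{u_n(p)}
\]
is analytic and bounded by $1$ on $\Omega_n$. We have
\[
  \Phi_{n+1}-\Phi_n=\frac{\log(1+\epsilon_n)}{e^{n+1}}
     +\frac{t\log(1+\epsilon'_n)}{d^{n+1}}.
\]
So the $\Phi_n$ converge to an analytic function $\Phi$ on $\Omega$ with
$|\Phi|\le1$ and $\Phi(p)=0$. The convergence is also $\tau$-adic, so the
Taylor series of $\Phi$ lies in $K[[\tau]]$ and is independent of $v$.

If $p'\in\Omega_n$ is another point at infinity, then $u_n(p')$ and $u_n(p)$
are congruent elements of $k^*$, hence equal. So starting from $p'$ gives the
same function on $\Omega$. We now choose $p\in\Pcal_0$ to minimize
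$t'=\ord_p(\Phi)/M_p$. If $t'$ is finite, Lemma~\ref{lem:schwarz} applies to
$\log|\Phi|+t'G$. Then $G=-\log|\Phi|/t'$ on $\Omega$, and
Lemma~\ref{lem:slopes} finishes the proof. So we may assume that the Taylor
series of $\Phi$ is zero.

\smallskip\noindent\emph{Step 4. The local degree.}
We claim that
\begin{equation}\label{eqn:delta}
  g^n/\beta\le\delta_n\le oMg^n.
\end{equation}
The upper bound follows from Step~1. For the lower bound, replace $\tau$ by
the formal parameter defined by
$\tau^{-M}=Y_0\prod_{i\ge0}(1+\epsilon'_i)^{1/d^{i+1}}$. Since $\Phi=0$,
there are constants $b_j,c_j$ with
\begin{equation}\label{eqn:bottcher}
  \begin{aligned}
  Y_j&=b_j\tau^{-Md^j}\prod_{i\ge j}(1+\epsilon'_i)^{-d^{j-i-1}},\\
  w_j&=c_j\tau^{oe^j}\prod_{i\ge j}(1+\epsilon_i)^{-e^{j-i-1}}.
  \end{aligned}
\end{equation}

Write $x_j=x\circ f^j$ and $y_j=y\circ f^j$, so that
\begin{equation}\label{eqn:xy}
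  y_j^\alpha=Y_j\qquad\text{and}\qquad x_j^\beta=(a_0+w_j)Y_j.
\end{equation}
Let $\omega$ be the $\beta$-th power of a primitive $g^n$-th root of unity,
and let $\sigma$ be the automorphism $\tau\mapsto\omega\tau$. For $j\ge n$
the integers $\ord_py_j$, $\ord_pw_j$ and $\beta\ord_px_j$ are divisible by
$g^n$. So $\sigma$ fixes the leading terms of $x_j$, $y_j$ and $w_j$.

Let $l\ge1$ be the least order of $\sigma(u)/u-1$ for $u\in\{w_j,Y_j\}$ and
$j\ge n$, and suppose that $l$ is finite. By~\eqref{eqn:xy}, we also have
$\sigma(u)/u\equiv1\pmod{\tau^l}$ for $u=x_j$ and $u=y_j$.
By~\eqref{eqn:HE}, each of $1+\epsilon_j$ and $1+\epsilon'_j$ is a quotient
of sums of the form $1+\sum\gamma_im_i$, where the $\gamma_i$ lie in $K$ and
the $m_i$ are Laurent monomials in $x_j,y_j,w_j$ of positive order. Hence
$\sigma$ fixes them modulo $\tau^{l+1}$. Now~\eqref{eqn:bottcher} contradicts
the definition of $l$.

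Therefore $\sigma$ fixes $x_n$ and $y_n$. So $\delta_n$ is at least the order
of $\omega$, which proves~\eqref{eqn:delta}.

\smallskip\noindent\emph{Step 5. Rational curves.}
Let $U_n$ be the normalization of the affine curve $Z_n$. The degree of
$U_0\to U_n$ tends to infinity, and the Euler characteristics satisfy
$\chi(U_0)\le\deg(U_0\to U_n)\chi(U_n)$. Since $\AA^1$ does not map onto
$\GG_m$, there is an $n_0$ such that the curves $U_n$ with $n\ge n_0$ are all
isomorphic to $\GG_m$ or all isomorphic to $\AA^1$.

In the first case the maps between them are monomials. So $G$ is invariant on
$U_{n_0}$ under infinitely many roots of unity. These have distinct
reductions, so by continuity $G$ depends only on the absolute value of the
coordinate $z$. It is a convex function of $\log|z|$ that is affine where it
is positive, and Lemma~\ref{lem:slopes} applies.

In the second case the maps $\theta_n:U_n\to U_{n+1}$ are polynomials of
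degree $\delta_{n+1}/\delta_n\le d^2$. On $U_n$ the function $Y$ is a
polynomial of degree $m_n=Md^n/\delta_n\to\infty$. Choose coordinates over
$K$ so that $Y$ is monic on $U_{n_0}$, each $\theta_n$ is monic, and the
zeros of $Y$ on each $U_n$ have sum $0$. The functions $\Gamma_n=G/m_n$ on
$U_n$ satisfy
\begin{equation}\label{eqn:Gamma}
  \Gamma_{n+1}\circ\theta_n=(\deg\theta_n)\Gamma_n,
\end{equation}
and they equal $\log|z|$ near infinity.

Let $r>R/m_n$ with $\exp(r)\in|\CC_v^*|$. The set
\[
  B_n(r)=\{\Gamma_n\le r\}=\{\log|Y|\le m_nr\}
\]
is a finite union of disjoint closed disks. The outward slopes of $\Gamma_n$
at their boundary points are positive and have sum $1$. By~\eqref{eqn:two},
each slope becomes an integer when multiplied by $m_n$ or by
$oe^n/\delta_n$. By~\eqref{eqn:delta}, the greatest common divisor of these
two integers is at most $b=oM\beta$. Hence $B_n(r)$ has at most $b$ disks.

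We claim that for fixed $r$ it is a single disk once $n$ is large.
By~\eqref{eqn:delta}, there is a $j$ such that the degree $L$ of
$U_n\to U_{n+j}$ satisfies $b\le L\le d^{2j}$ for all $n\ge n_0$. Suppose
that $B_{n+j}(r)$ contains two disks, whose preimages consist of $c_1$ and
$c_2$ disks. In residue characteristic zero, these preimages contain
$2L-c_1-c_2$ of the $L-1$ critical points. Thus $c_1+c_2>b$. But they are
components of $B_n(r/L)$, which is impossible for large $n$.

So for large $n$ the set $B_n(r)$ is the disk $\log|z|\le r$, and
$\Gamma_n=\log|z|$ outside it. The roots of $\theta_n$ lie in $B_n(r)$, so
its coefficients have absolute value at most $\exp(d^2r)$. They lie in $K$
and $v$ is discrete. If we fix $r$ small enough, then $\theta_n$ is monic
with $v$-integral coefficients for all large $n$. The function $\log^+|z|$
then also satisfies~\eqref{eqn:Gamma}, and it differs from $\Gamma_n$ by at
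most $r$. Iterating~\eqref{eqn:Gamma} gives $\Gamma_n=\log^+|z|$. Hence
$\mu_{Z_n,v}$ is a point mass.
\end{proof}

\section{The classification of small curves}\label{sec:proof}

We first dispose of the split maps that occur in
Proposition~\ref{prop:weights}(c). This case is close to results
in~\cite{MS}, and a direct argument is short.

\begin{lemma}\label{lem:split}
If $Z$ is small and Proposition~\textup{\ref{prop:weights}(c)} holds, then
$f_1$ and $f_2$ are isotrivial.
\end{lemma}

\begin{proof}
Fix $v$. For the weights $(1,1)$ we have $G=\max\{G_1(x),G_2(y)\}$, where
$G_i$ is the Green function of $f_i$. Let $\Omega$ be the component of
$\{G>0\}$ containing a pole $p$ of $y$. The function $G_2(y)-G$ is
subharmonic and nonpositive on $\Omega$ and vanishes near $p$, so it vanishes
on $\Omega$. Thus $x$ has no pole in $\Omega$, and the maximum principle
gives $G_1(x)=0$ there.

By Theorem~\ref{thm:known}(a), both $dd^cG_1(x)/\deg x$ and
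$dd^cG_2(y)/\deg y$ are equal to $\mu_{Z,v}$. So
\[
  \frac{G_2(y)}{\deg y}-\frac{G_1(x)}{\deg x}
\]
is harmonic apart from logarithmic poles at infinity, and it has only
finitely many slopes. It equals $G/\deg y$ on $\Omega$, so $\mu_{Z,v}$ has an
atom by Lemma~\ref{lem:slopes}. The images of $\mu_{Z,v}$ under $x$ and $y$
are the canonical measures of $f_1$ and $f_2$. As $v$ was arbitrary,
Theorem~\ref{thm:known}(c) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
The listed curves are small. For (a), take iterated preimages of points
inside a periodic image of $Z$. For (b), take the $k$-points of $Z$. For (c),
the points of $Z$ that $f^{2n}$ maps into $k^2$ are infinite in number and
have canonical height $O(d^{-2n})$.

Conversely, let $Z$ be small and not preperiodic. If $f$ has coefficients in
$k$, then every place is good. Proposition~\ref{prop:atoms} says that the
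vector of coefficients of $s_0$ has height zero, so $Z$ is defined over $k$.
It therefore suffices to prove that $f$ is isotrivial or that (c) holds.

We apply Proposition~\ref{prop:weights}. In its case (b), the point $c$ has
canonical height zero for the polynomial $x\circ f^2$ and is not preperiodic.
By Theorem~\ref{thm:known}(c), that polynomial has coefficients in $k$ after
an affine change of $x$. Then $c\in k$, which is statement (c) of the
theorem.

In the other two cases we show that $f$ is isotrivial. For this we may
replace $k$ by an uncountable algebraically closed extension $k'$ that is
linearly disjoint from $\Kbar$ over $k$. Heights of $\Kbar$-points do not
change. Moreover, the conjugacy class of $f$ is constructible over $\Kbar$.
If it has a $k'$-point, then it contains a dense open subset of a variety
defined over $k$, and so it has a $k$-point.

In case (c) of Proposition~\ref{prop:weights}, Lemma~\ref{lem:split} shows
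that $f^2$ is isotrivial. As we saw above, $Z$ is then defined over $k$ in
the corresponding coordinates. So $Z$ has uncountably many points of height
zero, and Lemma~\ref{lem:criterion} applies.

In case (a), Proposition~\ref{prop:isoinfinity} puts us in the setting of
Sections~\ref{sec:fast} and~\ref{sec:slow}. We claim that the set
\[
  J=\bigl\{n:\|s_n\|_v=1\text{ for all $v$}\bigr\}
\]
is infinite. If some branch is fast, this follows from
Propositions~\ref{prop:fast} and~\ref{prop:bounded}. Otherwise it follows
from Propositions~\ref{prop:slow} and~\ref{prop:atoms} together
with~\eqref{eqn:atleastone}.

There are $m,n\in J$ for which $s_m^\lead$ and $s_n^\lead$ are not
proportional. In the fast case this is because $\Delta(Z_n)$ contains $a_n$
and the $a_n$ are distinct. In the slow case it is because $D_n\to\infty$. If
$s_n$ were constant on $Z_m$ and $s_m$ were constant on $Z_n$, then each
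polynomial would divide a translate of the other, and their leading forms
would be proportional. So we may assume that $s_n$ is not constant on $Z_m$.

Lemma~\ref{lem:small}(b), applied to $s_n-c$ for all $c\in k$, now gives
uncountably many points of canonical height zero on $Z_m$. This curve is not
preperiodic for the original map $f$, so $f$ is isotrivial by
Lemma~\ref{lem:criterion}.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:MM}}]
The map and the curve are defined over a finitely generated extension $K$ of
$k=\bar\QQ$, and $K\ne k$. Preperiodic points are defined over $\Kbar$ and
have canonical height zero, so the curve is small. Case (b) of
Theorem~\ref{thm:main} is excluded by hypothesis. In case (c) the line
contains a preperiodic point, so $c$ is preperiodic for $x\circ f^2$, and the
line is preperiodic.
\end{proof}

\end{document}
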